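\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ty}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Foulkes' Conjecture for almost all pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Foulkes' Conjecture predicts that $\Sym^m(\Sym^n V)$ embeds in $\Sym^n(\Sym^m V)$ whenever $m\le n$. We prove it, in every dimension, when $(1+\eps)m\le n\le m/\eps$ and $m$ is large in terms of $\eps$. It follows that the conjecture is true for almost all pairs $m\le n$; the pairs for which it was previously known have density zero. We also prove the conjectured inequality of multiplicities, for all $m\le n$, for partitions with at most $n-m$ boxes outside the first two rows and the first column.
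\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions about characters of symmetric groups concerns their actions on set partitions. Let $\phi^{(m^n)}$ be the permutation character of $S_{mn}$ on set partitions into $n$ sets of size $m$. In 1950 Foulkes \cite{Foulkes} conjectured that if $m\le n$ then
\begin{equation}\label{eq:F}
\langle \phi^{(m^n)},\chi^\lambda\rangle\ \ge\ \langle \phi^{(n^m)},\chi^\lambda\rangle
\end{equation}
for every partition $\lambda$ of $mn$. The two sides are the multiplicities of the irreducible $\GL(V)$-module of highest weight $\lambda$ in $\Sym^n(\Sym^mV)$ and $\Sym^m(\Sym^nV)$. Our main result is the following.

\begin{theorem}\label{thm:main}
For each $\eps>0$ there exists $m_0$ such that if $m\ge m_0$ and $(1+\eps)m\le n\le m/\eps$, then \eqref{eq:F} holds for every partition $\lambda$ of $mn$.
\end{theorem}

The theorem omits only a proportion $O(\eps)$ of all pairs, so it has the following consequence.

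\begin{corollary}
The proportion of pairs $m\le n\le N$ for which Foulkes' Conjecture is true tends to $1$ as $N\to\infty$.
\end{corollary}

One step of the proof requires no assumption on the size of $m$.

\begin{theorem}\label{thm:hook}
Let $m\le n$. If $\lambda$ has at most $n-m$ boxes outside its first two rows and its first column, then \eqref{eq:F} holds.
\end{theorem}

We do not settle the whole conjecture. In particular, the case $n=m+1$ is not covered, and we have not computed $m_0$.

\subsection{Earlier work}
The conjecture was proved for $m\le5$ in \cite{DS,McKay,CIM}, and for $m=6$ in the recent preprint \cite{OAI1}. Evseev, Paget and Wildon \cite{EPW} used their character deflations to obtain a recursion for the multiplicities, and so verified it for $m+n\le 19$. Brion \cite{Brion} proved it for $n$ sufficiently large in terms of $m$, and the preprint \cite{OAI2} gives the range $n\ge m(m-1)$. Together these results cover $O(N^{3/2})$ of the pairs $m\le n\le N$. For the stable range, in which $\lambda$ has at most $m$ boxes below its first row, see \cite{BP}.

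Most of these results rest on the Foulkes--Howe map $\Sym^m(\Sym^nV)\to\Sym^n(\Sym^mV)$ of \cite{Howe}, which is not always injective \cite{MN}. We use this map only for Theorem~\ref{thm:hook}. Elsewhere we compare the multiplicities directly. The main difficulty is that their ratio can be extremely close to $1$. We therefore subtract a common part from both and compare what remains.

Several ideas are borrowed. In \S\ref{sec:hook} we remove one linear factor at a time, as in McKay's propagation theorem \cite{McKay}, and we adapt the vanishing argument for Koszul modules in \cite{AFPRW} (see also \cite{RS}). In \S\ref{sec:wide} we make effective the principle that a faithful action of a finite group on a domain is generically regular; for its use in asymptotics see \cite{Howe2,Kuppel}. The description of semi-invariants in \S\ref{sec:semi} is classical. The double counting in \S\ref{sec:cold} is a form of the switching method from graph enumeration.

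\subsection{Outline of the paper}
From \S\ref{sec:wide} onwards we fix $\eps\in(0,\frac12]$, assume that $(1+\eps)m\le n\le m/\eps$, and let $m\to\infty$. All estimates are uniform in $n$ and $\lambda$. We write
\[ X=\langle \phi^{(n^m)},\chi^\lambda\rangle,\quad Y=\langle \phi^{(m^n)},\chi^\lambda\rangle,\quad \mu=(\lambda_2,\lambda_3,\ldots),\quad \nu=(\lambda_3,\lambda_4,\ldots), \]
and $k=|\nu|$. We may assume that $\ell(\lambda)\le m$, since otherwise $X=0$. By Theorem~\ref{thm:hook}, proved in \S\ref{sec:hook}, we may also assume that
\begin{equation}\label{eq:nothook} k-\ell(\nu)>\eps m. \end{equation}

Fix $\beta>0$ small in terms of $\eps$, and then $\gamma>0$ small in terms of $\beta$. In \S\ref{sec:wide} we treat the case $k\ge m^{2-\beta}$. In \S\ref{sec:semi} we introduce semi-invariants, and in \S\ref{sec:low} we use them when $|\mu|\le m^{2-\gamma}$. The remaining partitions occupy \S\S\ref{sec:count}--\ref{sec:cold}, and \S\ref{sec:proof} completes the proof.

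The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $\eps$ unless we say otherwise. We identify polynomial representations with their characters, using the notation of \cite{Macdonald}. We write $[A:\kappa]$ for $\langle A,s_\kappa\rangle$, and $A\le B$ if $B-A$ is Schur positive. We often use the fact that $h_\rho\le h_\pi$ when $\rho$ dominates $\pi$.

\section{Partitions close to a hook}\label{sec:hook}

Let $x,u,w_1,w_2,\ldots$ be commuting variables and let $\xi$ be an anticommuting variable. We consider forms in these variables over a Grassmann algebra, the coefficients of monomials divisible by $\xi$ being odd. The \emph{$w$-degree} of a coefficient is the degree of its monomial in the $w_i$.

\begin{proposition}\label{prop:chow}
Let $T$ be a polynomial in the coefficients of a form of degree $n$, homogeneous of degree $m$ and of $w$-degree $r$. If $n\ge m+r$ and $T$ vanishes on all products of linear forms, then $T=0$.
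\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:hook}]
The Foulkes--Howe map sends $T$ to $T(\ell_1\cdots\ell_n)$, where the $\ell_i$ are linear forms. It comes from a homomorphism of $S_{mn}$-modules. If $\chi^\lambda$ occurs in the kernel of this homomorphism, then the Schur functor of shape $\lambda$ occurs in the kernel on our superspace. By \cite{BR}, this Schur functor has a weight vector of degrees $\lambda_1$, $\lambda_2$, $\ell(\nu)$ in $x$, $u$, $\xi$, and so of $w$-degree $|\nu|-\ell(\nu)\le n-m$. This contradicts the proposition.
\end{proof}

The proof of the proposition requires the following lemma. Let $\mathcal P_j$ be the space of polynomials of degree at most $j$ in one variable.

\begin{lemma}\label{lem:bott}
Let $a\ge2$ and $l\ge0$. Let $\Lambda_{F,G}$ be a linear functional on $\mathcal P_{2a+l-2}$ that depends polynomially on $(F,G)\in\mathcal P_a\times\mathcal P_l$, with bidegree $(e,d)$. Suppose that $d<a$ and $e+1<a+l$. If $\Lambda_{F,G}(G(FH'-F'H))=0$ for all $F$, $G$ and all $H\in\mathcal P_a$, then $\Lambda=0$.
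\end{lemma}

\begin{proof}
Let $\mathcal R$ be the tautological subbundle on $\mathrm{Gr}(2,\mathcal P_a)$. On $\mathrm{Gr}(2,\mathcal P_a)\times\mathbf P^l$ put $\mathcal L=\det\mathcal R^*\boxtimes\mathcal O(1)$ and $\mathcal F=\Sym^e\mathcal R^*\boxtimes\mathcal O(d)$. Independent polynomials have non-zero Wronskian, so $G(FH'-F'H)$ defines a surjection $\mathcal P_{2a+l-2}^*\otimes\mathcal O\to\mathcal L$. By hypothesis, $\Lambda$ is a section of its kernel twisted by $\mathcal F$. By the Koszul resolution of this kernel, it suffices to show that $H^{i-1}(\mathcal F\otimes\mathcal L^{-i})=0$ for $1\le i\le 2a+l-2$.

By Bott's Theorem \cite[Chapter 4]{Weyman}, $\Sym^e\mathcal R^*(-i)$ has cohomology only in two cases: in degree $a-1$ when $a\le i\le e+1$, and in degree $2a-2$ when $i>e+a$. In both cases $i>d$, so $\mathcal O(d-i)$ has cohomology only in degree $l$. The total degree equals $i-1$ only if $i=a+l$ in the first case or $i=2a+l-1$ in the second. Both are excluded.
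\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chow}]
Take a counterexample with $m+r$ minimal. Put $\ell_i=u-t_ix-\theta_i\xi+y_i\cdot w$, with $\theta_i$ odd, and $f=\ell_1\cdots\ell_n$. A bar indicates that $w$ is set to $0$, and $U_j$ denotes the forms of degree $j$ in $x,u,\xi$. Let $S(\varphi)$ be the derivative of $T$ at $f$ in the direction $\varphi$. It is symmetric in the triples $(t_i,\theta_i,y_i)$ and has degree at most $m-1$ in each. If $\varphi$ has degree $r'$ in $w$, then $S(\varphi)$ is homogeneous of degree $r-r'$ in $y$. By minimality, applied to the partial derivatives of $T$, it suffices to prove that $S=0$. We use three facts.
\begin{itemize}
\item[(a)] $S(\ell f/\ell_i)=0$ for each linear form $\ell$.
\item[(b)] $S(\ell_i\varphi)$ is independent of $y_i$. Indeed, the coefficient in $T(\ell_ih)$ of a non-constant monomial in $y_i$ has $w$-degree less than $r$ in $h$, and vanishes when $h$ is a product of linear forms. It is therefore zero. Now differentiate in $h$.
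\item[(c)] $T$ is unchanged when linear combinations of the $w_i$ are added to $x$, $u$ or $\xi$, because the corresponding derivatives of $T$ have $w$-degree $r-1$ and vanish on products.
\end{itemize}
We first show that $S$ kills the forms of degree $r$ in $w$. For $r=0$ this follows from (a), since the forms $\bar\ell\bar f/\bar\ell_i$ span $U_n$ when the $t_i$ are distinct.

\smallskip\noindent\emph{The case $r\ge2$.}
By (b), $S(\xi w_p f/\ell_1\ell_j)$ involves no $y_i$ other than $y_1$ and $y_j$. By (c), it is invariant under the substitutions $y_i\mapsto y_i+\alpha+t_i\alpha'$. It is therefore independent of $y$, and since it has degree $r-1$ in $y$, it is zero. Applying (c) to $\xi$ now gives $S(w_pw_qf/\ell_1\ell_j)=0$.

Set $y_j=0$ for $j>1$ and put $v=y_1\cdot w$. By (b), if $\varphi$ has degree less than $r$ in $w$ then
\begin{equation}\label{eq:shift} S(v\varphi)=-S(\bar\ell_1\varphi).\end{equation}
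The forms $f/\ell_1\ell_j$ span $U_{n-2}$ modulo $\xi$. Hence $S$ kills $w_p\xi U_{n-2}$. By \eqref{eq:shift} it kills $vw_p\xi U_{n-3}$, and so all of $vw_pU_{n-2}$. By \eqref{eq:shift} again it kills $v^{r-1}w_pU_{n-r}$. In this degree $S$ does not depend on $y_1$, and the claim follows.

\smallskip\noindent\emph{The case $r=1$.}
Set $x=1$. For $\varphi\in\mathcal P_{n-2}$ let $B(\varphi)=S(w_p\xi\varphi)$. By (a) it suffices to show that $B=0$. Let $B_{ij}$ be the value of $B$ on $\prod_{h\ne i,j}(u-t_h)$. When $t_i=t_j$, subtracting the instances of (a) for $i$ and $j$ gives $(\theta_i-\theta_j)B_{ij}=0$. So $B_{ij}$ is then a multiple of $\theta_i-\theta_j$, and hence antisymmetric in $\theta_i$ and $\theta_j$. It is also symmetric. Thus $B_{ij}$ vanishes when $t_i=t_j$.

Fix a set $I$ of $l$ indices and let $a=n-l$. The coefficient of $\prod_{i\in I}\theta_i$ in $B$ is antisymmetric in the $t_i$ with $i\in I$. Divide it by their Vandermonde determinant, and rename the quotient $B$. This is symmetric of degree at most $m-1-l$ in each $t_i$ with $i\in I$, and symmetric of degree at most $m-1$ in each of the others. We may assume that $l\le m-1$, so $a\ge2$. Put $F=\prod_{i\notin I}(u-t_i)$ and $G=\prod_{i\in I}(u-t_i)$. Write $B(\varphi)=\sum_ic_i\operatorname{Res}_{t_i}\varphi/FG$, so that $c_i-c_j=(t_i-t_j)B_{ij}$, and define
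\[ \Lambda(P)=\sum_ic_i\operatorname{Res}_{t_i}\frac{P}{F^2G}\qquad\text{for } P\in\mathcal P_{2a+l-2}. \]
The residues sum to zero, so $\Lambda$ depends only on the differences of the $c_i$.

Let $o=1$, $2$ or $3$ according as two, one or none of $i,j$ lie in $I$. Then $(t_i-t_j)^o$ divides $c_i-c_j$; for $o=3$ we use the symmetry of $B_{ij}$. Along $t_i=t_j$ the residues at $t_i$ and $t_j$ have poles of order at most $o$, and their sum is regular. Hence $\Lambda$ is polynomial in $t$. Normalizing $c_j=0$ and letting $t_j\to\infty$ shows that its degree in $t_j$ is at most $m-2$ if $j\notin I$, and at most $m-1-l$ if $j\in I$. By symmetry, $\Lambda$ extends to a form of bidegree $(m-2,m-1-l)$ in $(F,G)$. Since $(H/F)'$ has no residues, Lemma~\ref{lem:bott} gives $\Lambda=0$. Therefore $B(\varphi)=\Lambda(F\varphi)=0$.

\smallskip
Finally, suppose that $S\ne0$, and let $r'<r$ be the largest degree in $w$ on which $S$ is non-zero. Fix a monomial $w^\alpha$ of degree $r'$. For $\varphi\in U_{n-r'}$, let $B(\varphi)$ be the coefficient in $S(w^\alpha\varphi)$ of some monomial in $y$, which we may suppose involves $y_1$. By (b) and the choice of $r'$, $B$ kills the multiples of $\bar\ell_1$. So $B(\xi u^j)=t_1^jB(\xi x^j)$, where $j=n-r'-1\ge m$. By the degree bound both sides vanish. Then $B(u^{j+1})=t_1^{j+1}B(x^{j+1})$ vanishes for the same reason. Thus $B=0$, a contradiction.
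\end{proof}

\section{Partitions with many boxes below the second row}\label{sec:wide}

\begin{proposition}\label{prop:wide}
If $k\ge m^{2-\beta}$ then $X\le Y$.
\end{proposition}

Let $x=(x_1,\ldots,x_n)$ be a tuple of vectors. For $I\subseteq\{1,\ldots,n\}$ let $[I]$ be the minor formed from the first $|I|$ coordinates of the $x_i$ with $i\in I$. For a partition $\pi$, let $\A_\pi$ be the span of the products of minors whose sizes are the column heights of $\pi$. This is the irreducible $\GL_n$-module of highest weight $\pi$. We write $\A_\pi[\alpha]$ for its part of multidegree $\alpha$. Then $Y$ is the dimension of the $S_n$-invariants in $\A_\lambda[(m^n)]$. A weight is \emph{balanced} if its entries differ by at most $1$.

\subsection{Separating an orbit}

\begin{lemma}\label{lem:pad}
Let $(x_i)_{i\in\mathcal W}$ be vectors over any field and let $a\ge1$. Suppose that, for each column height $h$ of $\pi$, each $S\subseteq\mathcal W$ has rank at least $h\min(1,a|S|/|\mathcal W|)$ in the first $h$ coordinates. If $|\alpha|=|\pi|$ and $0\le\alpha_i\le a|\pi|/|\mathcal W|$ for all $i\in\mathcal W$, then some product of minors in $\A_\pi[\alpha]$ is non-zero at $x$.
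\end{lemma}

\begin{proof}
Take $\alpha_i$ copies of $x_i$, and one matroid for each column of $\pi$. The size of each subset is at most the sum of its ranks. By the matroid partition theorem \cite{EF}, the copies can be partitioned into independent sets, one for each column. Since $|\alpha|=|\pi|$, these sets are bases.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $h\ge3$. Suppose that $|\pi|\ge m^{2-3\beta}$, and that the column heights of $\pi$ lie in $[h,2h)$ and are at most $m$. If $\alpha$ is balanced and $|\alpha|=|\pi|$, then there exist $g_\tau\in\A_\pi[\alpha]$, for $\tau\in S_n$, such that $\det(g_\tau(\sigma x))_{\sigma,\tau}$ is a non-zero polynomial. If $h=3$, the same holds with $m$ vectors in place of $n$.
\end{lemma}

\begin{proof}
It suffices to find a point $x$ over some field with the following property: for each balanced $\alpha$, some element of $\A_\pi[\alpha]$ is non-zero at $x$ and zero at every other $\sigma x$. For then, by relabelling, we can make the matrix diagonal at $x$; in positive characteristic we lift the coefficients to $\mathbf Z$. In each of two cases we build such a function from a few columns of $\pi$, with degree $o(m^{1-3\beta})$ in each $x_i$. Lemma~\ref{lem:pad} then supplies a factor, made from the other columns, that corrects the weight.

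\smallskip\noindent\emph{Case 1: $h\le m^{1-5\beta}$.} This case does not use $n>m$. Let $C_0$ be a large absolute constant, and let $p$ be the least prime with $p\ge C_0$ and $p^{h-1}\ge n^{1.2}$. Divide the indices into windows $\mathcal W$ with $C_0h\le|\mathcal W|<2C_0h$. Choose the $x_i\in\mathbf F_p^{2h}$ successively at random, subject to their first $h$ coordinates defining distinct projective points. This restriction at most doubles each conditional probability. With positive probability the following hold for every window and every $h'\in[h,2h)$, in the first $h'$ coordinates.
\begin{itemize}
\item[(i)] A subspace of dimension $r<h'$ contains at most $r|\mathcal W|/4h'$ points of the window.
\item[(ii)] No other tuple of distinct points of $x$ is projectively equivalent to $(x_i)_{i\in\mathcal W}$.
\end{itemize}
Indeed, if (i) fails then some $N=\lfloor r|\mathcal W|/4h'\rfloor+1\ge C_0r/8$ points have rank at most $r$. At least $N/2$ of them lie in the span of their predecessors. This has probability at most $(C(h/r)p^{-(h'-r)/2})^N\le p^{-C_0h/64}$. Given (i), a non-scalar matrix fixes at most $|\mathcal W|/4$ of the points. So a failure of (ii) gives $|\mathcal W|/6$ disjoint pairs of points related by one matrix. This has probability at most $p^{4h^2}2^{|\mathcal W|}(2np^{1-h})^{|\mathcal W|/6}$. Both bounds are $o(n^{-3})$.

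Take any $8C_0$ columns of $\pi$. Let $\mathcal E$ be the span of the corresponding products of minors on $\mathcal W$ of a fixed balanced weight. By (i) and Lemma~\ref{lem:pad}, any choice of minors for two of the columns can be completed to such a product by minors that are non-zero at $x$.

Suppose that, on $\mathcal E$, evaluation at $\sigma x$ is a non-zero multiple of evaluation at $x$. Then the same minors of the relevant sizes vanish at both points. Let $\varrho(I)=[I](\sigma x)/[I](x)$ for the others. Exchanging $i$ and $j$ between two columns shows that $\varrho(A\cup i)/\varrho(A\cup j)$ does not depend on $A$. By (i), any three indices have a common $A$ for which these minors are non-zero. Hence this ratio has the form $s_i/s_j$. By basis exchange, $\varrho(I)$ is proportional to $\prod_{i\in I}s_i$. Now (ii) shows that $\sigma$ is the identity on $\mathcal W$.

Choose $F,G\in\mathcal E$ at random with $F(x)=0$ and $G(x)=1$. Then $G^{p-1}-F^{p-1}$ is non-zero at $x$. If $\sigma$ is not the identity on $\mathcal W$, it vanishes at $\sigma x$ with probability at least $(1-1/p)^2\ge\frac12$. There are at most $n^{|\mathcal W|}$ restrictions of $\sigma$ to consider, so a product of $O(h\log n)$ such functions vanishes for all of them. We do this for every window. The degree in each $x_i$ is $O(ph\log n)=o(m^{1-3\beta})$. Columns are used in batches of $p-1$ of equal height, and at most $ph$ columns are left out of batches, so there are enough.

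\smallskip\noindent\emph{Case 2: $h>m^{1-5\beta}$.} Fix an even $d\ge10$ with $(1-2/d)(1+\eps)\ge1+\eps/2$. There are $d$-regular graphs with trivial automorphism group on every large number of vertices \cite{MW}. Adding one vertex of a suitable degree in $[d+2,3d/2+1]$, we obtain a graph $\Gamma$ with $n$ edges and trivial automorphism group. Let the vectors $x_e$ be indexed by the edges, subject to one generic linear relation on the star of each vertex, and take generic coordinates.

The relations among a set $S$ of these vectors are spanned by one relation for each component of $\Gamma-S$ that is a tree, supported on the edges meeting that tree. A tree component with $v$ vertices is incident with $S$ at least $(d-2)v+2\ge d$ times. So $S$ has rank at least $(1-2/d)|S|$, and Lemma~\ref{lem:pad} applies with $a=1+\eps/2$. Call $S$ \emph{small} if $|S|\le 3d/2+1$. A tree with two leaves requires $|S|\ge2d-3$, so the minimal small dependent sets are exactly the stars.

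Let $R$ contain each edge independently with probability $q=m^{-6\beta}$. Let $S$ be small and independent, and condition on $S\subseteq R$. The probability that a tree component of $\Gamma-R$ meets an edge of $S$ is at most $\sum_vC^vq^{\max(1,v-|S|)}=o(1)$. If there is no such component, then every maximal independent subset of $R$ contains $S$. Moreover $|R|\le h$ with probability $1-o(1)$. Since $\beta$ is small, $q^{|S|}\ge m^{-1/3}$. It follows that there are $\lceil\sqrt m\rceil$ independent sets of size at most $h$ such that each small independent set lies in one of them.

Extend these to independent sets whose sizes are column heights of $\pi$, and multiply their minors. If the product is non-zero at $\sigma x$, then $\sigma$ preserves the small independent sets. It therefore permutes the stars, and so $\sigma=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wide}}
Choose $h\ge3$ so that the columns of $\lambda$ with heights in $[h,2h)$ contain at least $k/\log_2n$ boxes. Let $\pi$ consist of every $\lceil m^\beta\rceil$th one of them. Choose a balanced $\alpha$ and take $g_\tau$ as in Lemma~\ref{lem:sep}. The map $F\mapsto(\sum_\sigma(Fg_\tau)(\sigma x))_\tau$ embeds $\A_{\lambda-\pi}[(m^n)-\alpha]$ in $n!$ copies of the space of invariants. A balanced weight has maximal multiplicity, and there are at most $(Cm)^n$ weights. Hence
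\[ \log Y\ge\log s_{\lambda-\pi}(1^n)-2n\log m-O(m). \]

We apply Weyl's formula $s_\lambda(1^n)=\prod_{i<j}(1+(\lambda_i-\lambda_j)/(j-i))$. When $\lambda$ is replaced with $\lambda-\pi$, a pair with $\pi_i-\pi_j=1$ lowers the logarithm by at most $1/(j-i)$; these losses total at most $2n$. A pair with $\pi_i-\pi_j\ge2$ has $\pi_i-\pi_j\le2m^{-\beta}(\lambda_i-\lambda_j)$, and so loses at most a fraction $4m^{-\beta}$ of its contribution. Put $\rho=\sum_i\log(1+\lambda_i/n)$. The same formula gives $\log s_\lambda(1^n)\le\rho n(1+\log n)$ and $s_\lambda(1^n)\ge e^{\rho(n-m)}s_\lambda(1^m)$. Therefore
\begin{equation}\label{eq:Ylow}
\log Y\ge\log s_\lambda(1^m)+(1-o(1))\rho(n-m)-2n\log m-O(m).
\end{equation}
Since $X\le s_\lambda(1^m)$, we are done if $\rho\ge3\eps^{-2}\log m$.

Otherwise only $O(1)$ rows are longer than $m^{3/2}$, and the other rows contain $O(m^{3/2}\log m)$ boxes. So $\lambda_1\ge cm^2$, $\lambda_3\ge cm^{2-\beta}$ and $\rho\ge(3-2\beta)\log m-O(1)$. Now use $m$ vectors, and let $\pi$ consist of $\lceil m^{2-3\beta}\rceil$ columns of height $3$. Multiply a basis of the $S_m$-invariants in $\A_\lambda[(n^m)]$ by the $m!$ functions of Lemma~\ref{lem:sep} and by the monomials in $\A_{(\lambda_1)}$. The products are linearly independent, so
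\[ X\,m!\binom{\lambda_1+m-1}{m-1}\le s_{\lambda+\pi+(\lambda_1)}(1^m)\le C^ms_\lambda(1^m). \]
The last step holds because only $3m$ factors in Weyl's formula change, all but $O(1)$ of them by a bounded ratio. Thus $\log X\le\log s_\lambda(1^m)-2m\log m+O(m)$. Comparing with \eqref{eq:Ylow} gives $X\le Y$. \qed

\section{Semi-invariants}\label{sec:semi}

Write $V=\C x\oplus V'$ and $V'=\C u\oplus W$, with $\dim W$ large. Let $F(z)=1+\sum c_\alpha z^\alpha$ be a generic power series, whose coefficients of degree $j$ span $\Sym^jV'$. Dehomogenizing identifies $\Sym^p(\Sym^qV)$ with the polynomials of degree at most $p$ in the $c_\alpha$ with $|\alpha|\le q$. With the usual normalization, the unipotent group $\mathcal U=\mathrm{Hom}(V',\C x)$ acts by $F\mapsto e^vF$, where $v$ is a linear form.

Let $M(p,q)$ be the space of $\mathcal U$-invariants. It is a $\GL(V')$-module, to which a summand of highest weight $\kappa$ contributes $(\kappa_2,\kappa_3,\ldots)$. Thus
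\[ X=[M(m,n):\mu],\qquad Y=[M(n,m):\mu]. \]
Both spaces contain $M(m,m)$. We put $Z=[M(m,m):\mu]$, and shall compare $X-Z$ with $Y-Z$. \emph{Degree} means degree in the $c_\alpha$, and \emph{weight} means degree as a representation of $\GL(V')$.

Write $\log F=\sum a_\alpha z^\alpha$. The invariants are the polynomials in the $a_\alpha$ with $|\alpha|\ge2$. The derivation $\partial/\partial a_\alpha=\sum_{\alpha'}c_{\alpha'}\,\partial/\partial c_{\alpha+\alpha'}$ preserves $M(p,q)$, and maps it to $M(p-1,q)$ when $|\alpha|=q$. Applying these last derivations to $M(m,j)/M(m,j-1)$ gives
\begin{equation}\label{eq:XZ}
X-Z\le\sum_{j=m+1}^n[h_jM(m-1,n):\mu].
\end{equation}
For $j\ge2$ let $g_j$ be the part of degree $j$ in $z$ of $F(z)^2F(-2z)$. Its coefficients lie in $M(3,j)$. They are non-zero multiples of the $a_\alpha$ with $|\alpha|=j$, modulo products of smaller ones, so they freely generate the invariants.

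\begin{lemma}\label{lem:raise}
Let $0\le l\le m$ and $p\le n-\delta m/2$, where $\delta>0$ is fixed. If $m-l+5\le w=o(m^2)$, then
\[ [M(p,m)/M(l-1,m):(\lambda_2-w,\nu)]\le C(Y-Z). \]
\end{lemma}

\begin{proof}
Cut the degrees from $l$ to $p$ into $O(1)$ intervals of length at most $\eps m/4$. For an interval starting at $l'$, take the least power of $a_{u^2}$ whose degree exceeds $m-l'$; its weight equals its degree. Bring the weight up to $w$ using $o(m)$ coefficients of the $g_j$, with $j\le m$, that involve only $u$. Degrees add under multiplication. So multiplying by this highest weight vector embeds the highest weight vectors in the subquotient for our interval into $M(n,m)/M(m,m)$.
\end{proof}

A \emph{block} is a pair $(y,s)\ne(0,0)$ of non-negative integers. It has \emph{height} $y$, \emph{width} $s$ and \emph{size} $y+s$. A \emph{type} $\ty$ is a finite multiset of blocks, and its \emph{energy} $e(\ty)$ is the sum of their heights. We attach the block $(y,s)$ to the variables $c_\alpha$ and $a_\alpha$ of degree $y$ in $u$ and $s$ in $W$. Each monomial in either set of variables then has a type. The multiplicity of $\nu$ in the $\GL(W)$-module of polynomials of type $\ty$ is
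\[ N(\ty)=\Bigl[\,\prod_{y,s}h_{\ty(y,s)}\circ h_s:\nu\Bigr], \]
where $\ty(y,s)$ is the multiplicity of $(y,s)$ in $\ty$.

Order types lexicographically by the numbers of blocks of each size, starting from the largest size, and break ties by any fixed lexicographic order. Let $N_p(\ty)\le N(\ty)$ be the multiplicity of $\nu$ among the leading parts of type $\ty$ of elements of $M(p,n)$, written in the $a_\alpha$. If all blocks of $\ty$ have size at most $m$, these elements lie in $M(p,m)$.

An \emph{exchange} deletes some blocks from a type and adds others of the same total width, subject to two conditions. The deleted widths must dominate the added widths. The added blocks of positive width must differ from each other and from the blocks that remain.

\begin{lemma}\label{lem:exchange}
\emph{(i)} The leading type of an element of $M(p,n)$ has at most $p$ blocks.

\emph{(ii)} If an exchange takes $\ty$ to $\ty'$, then $N(\ty)\le N(\ty')$. If it adds $t$ blocks, all of size between $2$ and $n$, then also $N_p(\ty)\le N_{p+3t}(\ty')$.
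\end{lemma}

\begin{proof}
For (i), differentiate with respect to the variables of a leading monomial in decreasing order of size. Each step lowers the degree. For (ii), the derivatives with respect to the variables of one block embed the leading parts of type $\ty$ in $\Sym^sW$ tensored with the leading parts of the type with that block deleted. Multiplication by coefficients of $g_{y+s}$ adds a block $(y,s)$. It is injective on the tensor product when this block is new or has width $0$. Now use $h_\rho\le h_\pi$. The proof for $N$ is the same.
\end{proof}

\section{Partitions with a long first row}\label{sec:low}

\begin{proposition}\label{prop:low}
If $|\mu|\le m^{2-\gamma}$ then $X\le Y$.
\end{proposition}

Put $R_p=M(p,m)/M(p-1,m)$, so that $Y-Z=\sum_{m<p\le n}[R_p:\mu]$. Taking terms of top degree, we regard elements of $R_p$ as invariant forms of degree $p$ on the series with $F(0)=0$. Let $\Omega=\sum_{j\ge0} h_j$. An irreducible module of highest weight $\kappa$ embeds in the cofree $\mathcal U$-module on its invariants, which has character $\Omega s_{(\kappa_2,\kappa_3,\ldots)}$. By the branching rule the two agree in weights up to $|\kappa|/2$. Hence, in weights up to $(p-1)m/2$, every invariant form of degree $p$ lies in $R_p$, and
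\begin{equation}\label{eq:cofree} \Omega R_p=h_p\circ(h_1+\cdots+h_m). \end{equation}
In this section let $r=\lfloor\eps m/10\rfloor$ and $\Pi=h_r\circ(1+h_2+\cdots+h_r)$.

\begin{lemma}\label{lem:surplus}
If $m<p\le n$ then $R_p\ge\bigl(h_p+\sum_{i=2}^rs_{(p-1,i)}\bigr)\Pi$.
\end{lemma}

\begin{proof}
Restrict to $F=\ell G$, where $\ell$ is linear and $G(0)=1$. The images of the $R_p$ form a ring. The image of $g_2$ is a non-zero multiple of $\ell^2$, and that of $g_3$ is a non-zero multiple of $\ell^3$, so this ring contains all forms of degree at least $2$ in $\ell$. The image of $g_{j+3}$ is $-2\ell^3g_j(G)$. Multiplication by its coefficients gives the polarization map
\[ \Sym^qV'\otimes\Sym^{j+3}V'\to\Sym^{q+3}V'\otimes\Sym^jV', \]
which is onto for $q\ge j$ by the representation theory of $\mathfrak{sl}_2$. So for $p\ge4r$ the image of $R_p$ contains all forms of degree $p$ in $\ell$, multiplied by up to $r$ coefficients of $g_2(G),\ldots,g_r(G)$. This accounts for $h_p\Pi$.

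On the kernel of the restriction, take the first-order term along $F=(\ell+\varphi)G$, where $\varphi$ has no terms of degree less than $2$. These terms form a module over the ring above. Solve $F=0$ for $z_u$ as a power series in the other variables. A coefficient of degree $i\ge2$ of the solution, multiplied by $c_u^{2i-1}$, is an invariant form of degree $2i-1$ in the kernel. Its first-order term is non-zero and independent of $G$, and depends only on $\ell$ and on the part of degree $i$ of $\varphi$ modulo $\ell$. It therefore generates $s_{(2i-2,i)}$. Multiplying by the image of $R_{p-2i+1}$ gives $s_{(p-1,i)}\Pi$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $R^{(p)}=R_{m+1}+\cdots+R_p$. For each $A>0$ there exists $C_A$ such that $h_jR^{(p)}\le m^{-A}R^{(p+C_A)}$ in weights up to $m^{2-\gamma}$, whenever $r/3\le j\le m$.
\end{lemma}

\begin{proof}
Here we use the variables $c_\alpha$ and record only the sizes of blocks. We let a smaller sum of squares of sizes lead, and break ties lexicographically. Let $F_i$ be the part of $F$ of degree $i$, and let $\omega$ be a primitive cube root of unity. The part of degree $2i$ of $F(z)F(-z)$ is invariant, with leading part $\pm F_i^2$. The part of degree $3i$ of $F(z)F(\omega z)F(\omega^2z)$ is invariant, with leading part $F_i^3$.

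At most $D=2m^{1-\gamma/2}$ different sizes occur in a monomial of the weights considered. Fix $t$, and consider the leading parts with a given multiset of sizes. There are at least $c_tm^{t-1}$ ways to multiply $t$ of the invariants above to get total degree $j$ in $z$, using distinct values of $i$ that do not occur in the multiset. Each embeds $\Sym^jV'$ tensored with these leading parts into the leading parts of $R^{(p+3t)}$ with a new multiset. Each new multiset arises in at most $(2D)^t$ ways. Now take $t$ large.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $j\ge m$ and $t\le r$. Consider polynomials in vectors $v_0,\ldots,v_t$ of multidegree $(j,j_1,\ldots,j_t)$. Let $I_l$ be the ideal of $2\times2$ minors of $(v_0,v_l)$. Then the $\mu$-isotypic component lies in $I_1^2+\cdots+I_t^2$.
\end{lemma}

\begin{proof}
Put $I=\sum I_l$. It suffices to show that the component lies in $I^{t+1}$. It is contained in the span of the products $\zeta(v_0)^{2t+2}\Phi$, where $\zeta$ is a linear form and $\Phi$ is a product of minors whose sizes are the column heights of some $\kappa\subseteq\mu$ with $|\mu/\kappa|=2t+2$. By \eqref{eq:nothook}, $\kappa$ has at least $t+1$ boxes below its first row. Since $\zeta(v_0)v_l\equiv\zeta(v_l)v_0$ modulo $I$, the product of $\zeta(v_0)^e$ with a minor of size at least $e$ lies in $I^{e-1}$. The lemma follows.
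\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
By \eqref{eq:XZ} and Lemma~\ref{lem:exchange}(i), $X-Z$ is at most the sum of the multiplicities $[h_jH:\mu]$, where $m<j\le n$ and $H$ runs over the products $\prod_{i=2}^nh_{t_i}\circ h_i$ with $\sum t_i<m$. We say that $H$ has $t_i$ factors of size $i$. Call a term \emph{ordinary} if $j\le n-r$ and $H$ is a summand of $\Pi$. Let $B$ be the sum of the other terms.

In such a term, let $H_0$ be the part of $H$ formed by the factors of size at most $r$, and let $l$ be their number. We have $h_j\le h_{m+1-l}h_y$, where $y=j-m-1+l$. Either $y\ge r$, or $H$ has a factor of size greater than $r$. By \eqref{eq:cofree}, the sum of $h_{m+1-l}H_0$ over all $H_0$ is at most $\Omega R_{m+1}$. Hence
\[ B\le n\sum[h_sh_yh_{j_1}\cdots h_{j_q}R_{m+1}:\mu], \]
where $s,y\ge0$, all $j_i>r$, and either $y\ge r$ or $q\ge1$. Replace $s$, $y$ and (if present) $j_1$ with nearly equal parts. Then cut all parts into pieces of size between $r/3$ and $m$. There are $t=o(m)$ pieces, and each sequence of pieces arises in at most $2^tm^{O(1)}$ ways. By Lemma~\ref{lem:absorb}, with $A$ large, $B\le m^{-5}(Y-Z)$.

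Let $B_0=\sum_p[h_p\Pi:\mu]$ and $B_1=\sum_{p,i}[s_{(p-1,i)}\Pi:\mu]$, where $m<p\le n$ and $2\le i\le r$. Then $X-Z\le B_0+B$, and $Y-Z\ge B_0+B_1$ by Lemma~\ref{lem:surplus}. The part of $I_l^2$ of bidegree $(j,j_l)$ is $\sum_{i\ge2}s_{(j+j_l-i,i)}$. So Lemma~\ref{lem:pair} bounds an ordinary term by a sum of terms of $B_1$, with $p=j+j_l-i+1$ and one factor removed from $H$. Each term of $B_1$ arises at most $r$ times. Thus $B_0\le mB_1+B$. It follows that $(1+1/m)B_0\le Y-Z+B$, and so $B_0+B\le Y-Z$.
\end{proof}

\section{Counting by types}\label{sec:count}

From now on we assume that $k<m^{2-\beta}$ and $|\mu|>m^{2-\gamma}$, so $\lambda_2\ge m^{2-\gamma}/2$. Let $\delta\in(0,\eps/4)$ be a constant, to be chosen last, and put
\[ r=\lceil k/m\rceil,\qquad m'=m-6r,\qquad n'=\lfloor n-\delta m\rfloor,\qquad E=10rm. \]
A type is \emph{admissible} if it has at most $n'$ blocks, all of size at most $m'$, and energy at most $\lambda_2-E$. Let $T$ be the sum of $N(\ty)$ over all admissible types. We show that $T$ gives a lower bound for $Y-Z$, and then give a first method for comparing other sums with $T$.

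\subsection{Shapes}
A \emph{shape} is a sequence $\tau=(\tau^1,\tau^2,\ldots)$ of partitions. Let $|\tau|$ be its number of boxes. Number rows from $0$, and let $e_0(\tau)$ be the sum of the row numbers of all the boxes. Put $A_\tau=[\prod_ss_{\tau^s}\circ h_s:\nu]$. By the Cauchy formula $N(\ty)=\sum_\tau N^\tau(\ty)$. Here $N^\tau(\ty)$ is $A_\tau$ times the number of ways to arrange the heights of the blocks of each width $s\ge1$ in a semistandard tableau of shape $\tau^s$. The sum of $N^\tau(\ty)q^{e(\ty)}$ over the types with at most $a$ blocks, all of size at most $b$, is $A_\tau G^{a,b}_\tau(q)$, where
\[ G_\tau^{a,b}(q)=h_{a-|\tau|}(1,q,\ldots,q^b)\prod_ss_{\tau^s}(1,q,\ldots,q^{b-s}). \]

Let $a,b\le n$ and write $[i]=1+q+\cdots+q^{i-1}$. By the hook-content formula, a non-zero $G_\tau^{a,b}$ is $q^{e_0(\tau)}$ times a product of at most $n$ ratios $[i]/[j]$, with $i\le2n$. For $q=e^{-t}\le1$, regard its terms as a probability distribution on the exponents. Taking logarithmic derivatives shows that
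\begin{equation}\label{eq:moments}
\text{mean}\le e_0(\tau)+n/t,\qquad\text{variance}\le\sigma^2,\quad\text{where }\sigma=\lceil2n^{3/2}\rceil.
\end{equation}

\subsection{From types to highest weight vectors}

\begin{proposition}\label{prop:transfer}
We have $T\le e^{o(m)}(Y-Z)$. If $\lambda_1-\lambda_2\ge(n-m)m/2$, then $T\le m^{O(1)}(Y-Z)$.
\end{proposition}

\begin{proof}
Let $w(e)$ be the coefficient of $q^e$ in $\sum_\tau A_\tau G_\tau^{n',m'}$. Each summand is a character of $\GL_2$ of degree $n'm'-k$, and so is symmetric and unimodal. Let $e^*=\min(\lambda_2-E,\lfloor(n'm'-k)/2\rfloor)$. Then $T\le mn\,w(e^*)$.

We claim that $w(e^*-8\sigma)\le w(e^*)/2$. For each summand that contributes to the left-hand side, choose $q\le1$ so that the mean is $e^*-2\sigma$. By Chebyshev's inequality, the interval $[e^*-4\sigma,e^*]$ is at least three times as likely as $[e^*-8\sigma,e^*-4\sigma)$. The coefficients increase on these intervals while $q^e$ decreases, and the claim follows.

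Hence, for some $e\in(e^*-8\sigma,e^*]$, the $\GL_2\times\GL(W)$-module $(n'm'-k-e,e)\otimes\nu$ has multiplicity at least $Tm^{-O(1)}$ in $\Sym^{n'}(\Sym^{m'}V)$. It can occur in the irreducible module $(\kappa_1,\kappa_2,\tilde\nu)$ only if $e\le\kappa_2\le e+k$, and by the branching rule it then occurs at most $[\Omega^2s_{\tilde\nu}:\nu]$ times. So there exist such a $\kappa_2$ and $s,s'\le k$ with
\[ \sum_{\tilde\nu}[M(n',m'):(\kappa_2,\tilde\nu)]\,[h_sh_{s'}s_{\tilde\nu}:\nu]\ge Tm^{-O(1)}. \]
Cut $s$ and $s'$ into at most $6r$ pieces of size at most $m/2$, and assign to them distinct integers $j\in(m',m]$. Multiplication by the corresponding $g_j$ shows that $M(n',m')\prod h_j\le M(p,m)$, where $p=n'+18r$. Since $\kappa_2\ge k$, Pieri's rule gives
\[ [M(p,m):(e_1,\nu)]\ge Tm^{-O(1)}\qquad\text{for some } e_1\in[e^*-8\sigma,\lambda_2-3m]. \]
If $\lambda_1-\lambda_2\ge(n-m)m/2$, then $e^*=\lambda_2-E$, and Lemma~\ref{lem:raise} with $l=0$ completes the proof.

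Otherwise $Z=0$. Pak and Panova \cite{PP} proved that $(ab-w,w)$ occurs in $\Sym^a(\Sym^b\C^2)$ whenever $a,b\ge8$ and $2\le w\le ab/2$. If $\lambda_2-e_1\le(n-p)m/2$, we multiply by such a highest weight vector, with $a=n-p$ and $b=m$, and are done. If not, then $e^*<\lambda_2-E$. So the \emph{order} $d=pm-k-2e_1$, which is the difference of the first two rows, satisfies $\lambda_1-\lambda_2<d=o(m^2)$. We shall reduce the order to $0$, keeping $\nu$ fixed, while raising the degree by $o(m)$ and dividing the multiplicity by at most $e^{o(m)}$. The result of \cite{PP} then applies.

The invariants of the unipotent radical of the parabolic subgroup with Levi factor $\GL_2\times\GL(W)$ form a module over the polynomials in the coefficients of a binary $m$-ic $f$. We may therefore multiply or contract the elements of our multiplicity space with covariants of $f$. Multiplying by $f$ if necessary, we make $d$ even. The transvectant $f_t=(f,f)_{m-t/2}$ has degree $2$ and order $t$, for $t\equiv2m\pmod4$. For $8\le t\le m$, the values of $f_t$ and $f_{t-4}$ at a point are non-proportional irreducible quadrics in $f$. So $f_t$ and $f_{t-4}$ are coprime for generic $f$. If $d\ge2t$, then no non-zero form of order $d$ is apolar to both. Contraction with one of them therefore has rank at least half the dimension of the multiplicity space. After $o(m)$ such steps, $d$ is bounded.

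Finally take $t\in\{6,8\}$. The map $f\mapsto f_t$ is dominant, because its derivative at $x^m+u^m$ is onto. A generic binary form of order $t$ has a closed $\mathrm{SL}_2$-orbit with stabilizer $\{\pm1\}$. So finitely many of its covariants of order $d$ generically span $\Sym^d\C^2$. Contraction with one of these gives order $0$, with a bounded loss.
\end{proof}

\subsection{Redistributing blocks}
Suppose that each type in a set $\mathcal S$ is changed by a random sequence of exchanges. The \emph{congestion} of this procedure is the maximum, over types $\ty'$, of the sum over $\ty\in\mathcal S$ of the probability that $\ty$ becomes $\ty'$. By Lemma~\ref{lem:exchange}, $\sum_{\mathcal S}N(\ty)$ is at most the congestion times the sum of $N(\ty')$ over the possible outcomes. We bound congestion step by step, dividing the number of ways to reverse a step by the number of ways to make it.

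\begin{lemma}\label{lem:redist}
There is a constant $K$ with the following property. Let $I,e,f,N_0$ be integers with $KI\le f\le\min(I^2,Im/3)$, $\,4E\le e\le In$, $\,ef\ge KI^3$ and $0\le N_0\le e/KI$. Let $\mathcal S$ be a set of types of energy at most $\lambda_2+E$. Suppose that each contains a multiset $B$ of at most $I$ blocks, of energy $e$ and total width $f$. Suppose that the other blocks number at most $n'-\lceil(1+\eps/2)I\rceil$ and have size at most $m'$, and that at most $N_0$ of them have width at least $f/4I$. Then
\[ \sum_{\ty\in\mathcal S}N(\ty)\le\bigl(C(1+N_0/I)^2(I^3/ef)^{\eps/2}\bigr)^I\,T. \]
\end{lemma}

\begin{proof}
Let $J=\lceil(1+\eps/2)I\rceil$. Fix $J$ widths in $[f/4I,f/I]$ with sum $f$, spread around $f/J$ so that none is repeated more than $CI^2/f$ times. They are dominated by the widths in $B$. Replace $B$ with distinct new blocks of these widths and of heights less than $\eps e/8I$. The result is admissible. For each width at least half of these heights are free, so there are at least $(cef/I^3)^J$ choices.

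To reverse the exchange we identify the new blocks, in at most $\binom{N_0+J}{J}$ ways, and choose $B$. With $z=I^3/2ef$, the number of choices for $B$ is at most
\[ z^{-I}\exp(2I)\prod_{y,s\ge0}\bigl(1-z\exp(-yI/e-sI/f)\bigr)^{-1}\le(Cef/I^3)^I. \qedhere \]
\end{proof}

\begin{corollary}\label{cor:large}
There is a constant $K_1$ such that if $\lambda_2k\ge K_1m^3$ then $X\le Y$.
\end{corollary}

\begin{proof}
The multiplicity $X$ is at most the sum of $N(\ty)$ over the types of energy $\lambda_2$ with at most $m$ blocks. Lemma~\ref{lem:redist}, with $B=\ty$ and $I=m$, gives $X\le2^{-m}T$. Now apply Proposition~\ref{prop:transfer}.
\end{proof}

We may therefore assume that $\lambda_2k<K_1m^3$, and so $k=O(m^{1+\gamma})$. Call a block \emph{long} if its width is at least $m^{1-3\gamma}$.

\begin{corollary}\label{cor:long}
Consider the types of energy between $\lambda_2/2$ and $\lambda_2+E$, with at most $(1+\eps/4)m$ blocks, all of height at most $n$, that have a long block and at most $m^{0.6}$ blocks of size greater than $m'$. The sum of $N(\ty)$ over these types is at most $\exp(-m^{0.6})T$.
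\end{corollary}

\begin{proof}
Let $I=\lceil m^{0.7}\rceil$. Let $B$ consist of a long block, the blocks of size greater than $m'$ and the $\lfloor I/2\rfloor$ highest blocks. Then $e\ge cIm^{1-\gamma}$ and $f\ge m^{1-3\gamma}$, and we may take $N_0=O(Im^{4\gamma})$. Since $ef/I^3\ge\sqrt m$ and $\gamma$ is small, Lemma~\ref{lem:redist} gives the bound $2^{-I}T$ for each of the $m^{O(1)}$ pairs $(e,f)$.
\end{proof}

\section{Hot shapes}\label{sec:hot}

Let $\eta>0$ be a small constant, to be chosen in terms of $\eps$ in \S\ref{sec:cold}. A shape $\tau$ is \emph{hot} if $e_0(\tau)\le\lambda_2-\eta m^2$. In this section constants may also depend on $\eta$.

\begin{proposition}\label{prop:hot}
Suppose that $\delta$ is small enough. Then the sum of $N^\tau(\ty)$, over hot shapes $\tau$ and types $\ty$ of energy at most $\lambda_2$ with at most $m$ blocks, all of size at most $n$, is $o(Y-Z)$.
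\end{proposition}

\begin{proof}
If there is a hot shape then $\lambda_2\ge\eta m^2$, so $k=O(m)$. There are then $e^{o(m)}$ shapes with $\sum s|\tau^s|=k$. By Proposition~\ref{prop:transfer} it suffices to show that the contribution of each is exponentially smaller than $T$. Choose constants $\eta\gg\delta_1\gg\delta_2\gg\delta$ and put $a=\lfloor\delta_1m\rfloor$. Given a hot shape $\tau$ with $A_\tau\ne0$ and $|\tau|\le m$, we define a smaller shape $\bar\tau$.

\emph{Case A: no column of $\tau$ has more than $|\tau|-\delta_2m$ boxes.} We obtain $\bar\tau$ by deleting the $\tau^s$ with $s>\sqrt m$.

\emph{Case B: some $\tau^j$ has a first column of length $l>|\tau|-\delta_2m$.} We let $\bar\tau^j$ be a column of length $\max(l-a,0)$, and let the other $\bar\tau^s$ be empty.

Let $\rho$ have a part $s$ for each box deleted from $\tau^s$. The polynomials of shape $\tau$ lie in the ideal generated by those of shape $\bar\tau$; in Case B this is an ideal of minors. So, for $0<q\le1$, the contribution of $\tau$ is at most
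\begin{equation}\label{eq:hotup}
A\,\Gamma\,G^{m,n}_{\bar\tau}(q)\,q^{-\lambda_2},\qquad\text{where } A=\Bigl[h_\rho\prod_ss_{\bar\tau^s}\circ h_s:\nu\Bigr],
\end{equation}
and $\Gamma$ is the number of multisets of blocks with widths $\rho$ and heights at most $n$. In Case A we have $\Gamma=e^{o(m)}$. In Case B we have $\Gamma\le(C/\delta_1)^{3a/2}$, since apart from at most $a$ parts equal to $j$, $\rho$ has at most $\delta_2m$ parts, of total $O(m)$.

Next we replace $\rho$ with a partition that it dominates. This will have $J$ parts, all at most $m/3$ and different from the widths used by $\bar\tau$. In Case A we cut up the parts exceeding $m/3$, so $J=O(\sqrt m)$. In Case B, if $j\ge2$ and $l\ge a$, we also cut each part $j$ into $j-1$ and $1$. Otherwise, in Case B, $\rho$ has at most $2a$ parts and $|\rho|>\eps m$ by \eqref{eq:nothook}, and we take $3a$ nearly equal parts. So $2a\le J\le3a$ throughout Case B. Give these widths distinct heights less than $m/2$. The number $\Gamma'$ of ways to do this is at least $1$ in Case A, and at least $(c/\delta_1)^{2a}$ in Case B.

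Let $G=G_{\bar\tau}^{n'-J,m'}$. Choose $q=e^{-t}$ so that its mean is $\lambda_2-E-Jm-2\sigma$, or take $q=1$ if the mean is already smaller there. By \eqref{eq:moments} and hotness, $t=O(1/m)$. Adding the $J$ new blocks to the types counted by $G$, and using Chebyshev's inequality, we obtain
\begin{equation}\label{eq:hotlow}
T\ge\tfrac34A\,\Gamma'G(q)\,q^{-\lambda_2+E+Jm+4\sigma}\ge A\,\Gamma'G^{n,m}_{\bar\tau}(q)\,q^{-\lambda_2}e^{-O(J+\delta m)-o(m)}.
\end{equation}
The second step follows from the product formula, because $m-m'=O(1)$ and the columns of $\bar\tau$ have length at most $(1-\delta_2)m$.

Put $\psi(z)=\log([n-z]/[m-z])$. The product formula also gives
\[ \log\frac{G^{n,m}_{\bar\tau}(q)}{G^{m,n}_{\bar\tau}(q)}=\sum_{0\le i<|\bar\tau|}\psi(i)-\sum_s\sum_{b\in\bar\tau^s}\psi(s-1-\mathrm{content}(b)). \]
The function $\psi$ is increasing, with slope at least $c/m$ on $[0,m)$. The argument attached to a box is at most its row number plus $\sqrt m$, and dropping this $\sqrt m$ changes the sum by $o(m)$. List the row numbers in increasing order, starting from index $0$. Then the $i$th is at most $i$. So the logarithm is at least $-o(m)$. In Case A the row numbers are also at most $|\bar\tau|-\delta_2m/2$, so the logarithm is at least $c\delta_2^2m$. Comparing \eqref{eq:hotup} with \eqref{eq:hotlow}, we gain an exponential factor from this logarithm in Case A, and from $\Gamma'/\Gamma\ge(c/\delta_1)^{a/2}$ in Case B.
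\end{proof}

\section{Cold types}\label{sec:cold}

A type is \emph{relevant} if it has fewer than $m$ blocks, all of size between $2$ and $n$, and its energy lies in $[\lambda_2-n,\lambda_2-m)$. By \eqref{eq:XZ} and Pieri's rule,
\begin{equation}\label{eq:relevant}
X-Z\le\sum_{\ty\text{ relevant}}N_m(\ty).
\end{equation}
A relevant type is \emph{cold} if $N^\tau(\ty)\ne0$ for some shape $\tau$ that is not hot.

\begin{proposition}\label{prop:cold}
If $\eta$ is small enough in terms of $\eps$, then the sum of $N_m(\ty)$ over the cold types is $o(Y-Z)$.
\end{proposition}

\subsection{The structure of a cold type}
Suppose that a cold type has $\ell$ blocks of width $0$ and $p$ of positive width, and put $l=\ell+p<m$. Let $D_s$ be the number of different heights among its blocks of width $s$. Put $d=p-D_1$; there are at most $d$ blocks of width at least $2$. Let $k_2$ be their total width.

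Arrange the heights in tableaux of a shape $\tau$ that is not hot. The heights of the blocks of width $0$, together with the amounts by which the entries of the tableaux exceed their row numbers, sum to less than $\eta m^2$. So the blocks of width $0$ have $O(\sqrt\eta\,m)$ different heights, and $D_1\le\ell(\tau^1)+O(\sqrt\eta\,m)$. Since $\tau^1\subseteq\nu$ and $\ell(\nu)\le m$, it follows from \eqref{eq:nothook} that
\begin{equation}\label{eq:dk} d+k_2\ge ck. \end{equation}
In particular $d\ge1$. Let $\theta$ be the power of $2$ with $\eps d/200<\theta\le\eps d/100$, and put
\[ Q=k/\theta,\qquad L=\lceil Q\log^2m\rceil. \]
Then $Q\ge1$ and $n/\theta=O(Q)$. Fix a large constant $Q_0$, depending only on $\eps$. By \eqref{eq:dk}, if $Q\ge Q_0$ then $k_2\ge ck$. We take $\eta$ small in terms of $Q_0$.

Call a block \emph{big} if it has width $0$ and size at least $\ell+3\theta$, or positive width and size at least $l-\eta\theta$, or size greater than $m'$. Let $i$ be the number of big blocks. We claim that
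\begin{equation}\label{eq:i} i=O(\sqrt\eta\,m). \end{equation}
The big blocks of width $0$ each have height at least a constant times their number, which gives the bound for them. Only $o(m)$ blocks are long, and every other big block has height at least $p-\eta m-o(m)$. At most $2\sqrt\eta\,m$ boxes of $\tau$ have row number at least $p-2\sqrt\eta\,m$. Such a block in any other box exceeds its row number by at least $\sqrt\eta\,m$. This proves \eqref{eq:i}.

Since $e_0(\tau)\le m^2/2$, the existence of a cold type implies that $\lambda_1-\lambda_2\ge(n-m)m/2$. Hence $T\le m^{O(1)}(Y-Z)$. Call a set of types \emph{negligible} if the sum of $N(\ty)$ over it is at most $m^{-A}T$ for every fixed $A$. In proving that a set is negligible we may fix $\ell$, $\theta$, $i$ and boundedly many other such parameters.

\begin{lemma}\label{lem:exceptional}
The cold types with $d\le m^{1-2\gamma}$ or $i\ge\theta/1000$ are negligible. So are those with a long block and $i\le m^{0.6}$.
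\end{lemma}

\begin{proof}
The second statement follows from Corollary~\ref{cor:long}. For the first, \eqref{eq:i} shows that $Q\ge Q_0$. Put $I_0=\lceil m^{1-2\gamma}\rceil$. Let $B$ consist of the blocks of width at least $2$, the big blocks and the $I_0$ highest blocks, and let $I=d+i+I_0$. Then $I=O(i+I_0)=O(\sqrt\eta\,m)$ and $f\ge ck$. The highest blocks have energy at least $cI_0m^{1-\gamma}$, and the big blocks have total size at least $ci^2$. So $e\ge cI^2$, and $ef/I^3\ge c/\sqrt\eta$. Now apply Lemma~\ref{lem:redist} with $N_0=0$.
\end{proof}

We set these types aside. For the others, $\theta\ge cm^{1-2\gamma}$ and $L\le m^{4\gamma}$.

\subsection{Two moves}
The following moves are used on types without long blocks. We make them at most $\theta/1000+1$ times each, and the parameters always refer to the original type.

\smallskip\noindent\emph{Discarding a big block.} Delete the block, and let $s$ be its width. If $s=0$, nothing is added. If $s\ge1$ and $D_s\le p-10\theta$, add a new block of width $s$ at a random free height less than $D_s+\theta$. This always applies when $s=1$. Otherwise $D_1,D_{s-1}<10\theta$, and we add blocks of widths $1$ and $s-1$ in the same way. We avoid blocks of size $1$. Each new block can be chosen in at least $\theta/2$ ways, so the additions have congestion $O(Q^2)$. Their total height is at most $p-9\theta$. The move therefore lowers the energy by at least $\ell+3\theta$, and by at least $\ell+8\theta$ if the deleted block had size greater than $m$.

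\smallskip\noindent\emph{Splitting with budget $\theta'$.} Here $\theta'$ is a fixed multiple of $\theta$, and $Q$ is large in terms of $\theta/\theta'$. There are at most $2d$ blocks of width at least $2$, and their total width is at least $ck$. So there is a power of two $j\ge cQ$ such that at least $ck/j^2$ blocks have width in $[j,2j)$. Delete one of them at random. Add $110$ random new blocks of the same total width, each of width at least $j/220$ and height at most $\theta'/110$. There are at least $cj^{109}\theta'^{110}$ ways to add them.

To reverse the move we identify the new blocks in $O(d^{110})$ ways. This determines the width of the deleted block, and so $j$. There are then $O(n)$ ways to restore that block, even when each height is counted with the resulting multiplicity. The congestion is therefore $O((\theta/\theta')^{110}Q^{-107})$. The energy rises by at most $\theta'$.

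\subsection{Types with many big blocks}

\begin{lemma}\label{lem:many}
The remaining cold types with $i\ge L$ are negligible.
\end{lemma}

\begin{proof}
Suppose first that there are no long blocks. Discard the big blocks in random order. When $t$ of them remain, the deletion has congestion $O(n/t)$. So this stage has congestion at most $(CQ^2n/i)^i$.

The heights of the blocks of width $0$ now form a partition with at most $\ell$ parts. Adjoin to its Young diagram a random multiset of $i$ columns with lengths in $(\ell,\ell+\theta]$. They can be recovered as its longest columns, so the congestion so far is at most $(CQ^3)^i$.

Finally do the following $i$ times. If $Q\ge Q_0$, split with budget $\theta$. If $Q<Q_0$, add a block of width $0$ and random height at most $\theta$. The latter has congestion $O(\sqrt\eta\,Q)$, because by \eqref{eq:i} the blocks of width $0$ still have only $O(\sqrt\eta\,m)$ different heights. By the choice of $Q_0$ and $\eta$, the total congestion is at most $2^{-i}\le2^{-\log^2m}$.

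The energy has fallen by at least $i\theta\ge E$. There are at most $m+2\theta\le n'$ blocks. Those of width $0$ have size at most $\ell+5\theta$, and the others have size less than $l-\eta\theta$; both bounds are less than $m'$. So the outcome is admissible, as required.

If there are long blocks, then $i>m^{0.6}$. We first cut them into at most $m^{5\gamma}$ blocks that are not long, placed at the lowest free heights. This has congestion at most $\exp(m^{6\gamma})$ and changes the energy and the other parameters too little to affect the argument.
\end{proof}

Put $b=\lfloor\eta\theta/2200\rfloor$. From now on constants may depend on $\eta$.

\begin{lemma}\label{lem:dense}
Consider the remaining cold types with $i<L$ and $Q<\sqrt{\log m}$. Those whose blocks of width $0$ have more than $b/\log^2m$ different heights in $[b,2b)$ are negligible.
\end{lemma}

\begin{proof}
Delete $L\lceil3n/b\rceil$ of these blocks, choosing their heights at random. Each deletion has congestion at most $2\log^2m$ and $n/b=O(\sqrt{\log m})$, so the total is $m^{o(L)}$. Discard the big blocks as before, and adjoin $i+L$ columns instead of $i$. The congestion is at most $m^{o(L)}(CQ^3)^i(CL/\theta)^L\le m^{-L/2}$. The energy falls by at least $2nL\ge E$, and the outcome is admissible.
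\end{proof}

\subsection{Proof of Proposition~\ref{prop:cold}}
The types that are left have $i<L$ and no long blocks. They may have too little spare energy to be made admissible, so we work with $N_m(\ty)$ itself. Let $l_*$ be $l$ rounded down to a multiple of $\lceil\eta\theta/20\rceil$. Fix $\theta$ and $l_*$, and put
\[ \lambda_2^*=\lambda_2-(m-l_*+5),\qquad j_0=l_*-0.9\eta\theta. \]

Suppose that $v<L$ blocks have size greater than $m$. Discard each of them, and add for each a block of width $0$ and random height in $(\ell+3\theta,\ell+4\theta]$. This block is among the $2L$ highest of width $0$. So each such replacement has congestion $O(Q^3L)=O(L^4)$. It lowers the energy by at least $4\theta$.

Next do the following $v+1$ times. If $Q\ge\sqrt{\log m}$, split with budget $\eta\theta/10$. Otherwise add $110$ blocks of width $0$ and random heights in $[b,2b)$. In the first case $L\le2Q^5$. In the second $L\le\log^3m$, and each addition has congestion at most $1/\log m$, because the types in Lemma~\ref{lem:dense} have been removed. In both cases the step has congestion at most $L^{-20}$ and raises the energy by at most $\eta\theta/10$.

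The difference between $\lambda_2^*$ and the energy was initially at least $l_*-4$, so it is still at least $l-\eta\theta/2$. Add blocks $(\lfloor\eta\theta/4\rfloor,0)$ until it is at most $l-\eta\theta/2$. This takes $O(L^2)$ blocks. Fewer than $L$ blocks have size at least $j_0$. So by adding one more block, of width $0$ and height between $2$ and $L+2$, we can make the difference an integer $j\in[j_0,m]$ that is not the size of any block. Summing over $v$, the whole procedure has congestion $O(L^{-17})$. It adds $o(m)$ blocks, all of size at least $2$. By Lemma~\ref{lem:exchange}, $N_m(\ty)\le N_{p'}(\ty')$ for the outcome $\ty'$, where $p'=m+o(m)$.

Take leading parts in $M(p',m)$ with respect to sizes only; these form $\GL(V')$-modules. Let $H_j$ be the sum of those with at least $l_*$ blocks, at most $L$ blocks of size at least $j_0$, and no block of size $j$. We have shown that the sum of $N_m(\ty)$ over our types is at most
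\begin{equation}\label{eq:final}
CL^{-17}\sum_{j_0\le j\le m}\ \sum_\kappa[H_j:\kappa],
\end{equation}
where, by the branching rule, $\kappa/\nu$ runs over the horizontal strips of size $\lambda_2^*-j$.

By Pieri's rule, the terms with $\kappa_1\le\lambda_2^*$ sum to $\sum_j[h_jH_j:(\lambda_2^*,\nu)]$. Multiplication by $g_j$ adds a block of the unused size $j$, and each multiset of sizes arises from at most $L+1$ values of $j$. By Lemma~\ref{lem:exchange}(i), therefore,
\[ \sum_jh_jH_j\le(L+1)\,M(p'+3,m)/M(l_*-1,m). \]
By Lemma~\ref{lem:raise}, these terms sum to $O(L)(Y-Z)$.

If $\kappa_1>\lambda_2^*$, then $\nu/(\kappa_2,\kappa_3,\ldots)$ is a horizontal strip of size $s=\kappa_1-\lambda_2^*+j>j$. Here $j\ge l/2\ge cm^{1-\gamma}$, since the $l$ blocks of the original type have total height at least $\lambda_2-n$. Bound $[H_j:\kappa]$ by the multiplicity of $(\kappa_2,\kappa_3,\ldots)$ in the part of $H_j$ of energy $\kappa_1$, and add a long block of width $s$ at the lowest free height. For each $j$ and $s$, this bounds the sum of these terms by the sum in Corollary~\ref{cor:long}. So in total they contribute $o(Y-Z)$.

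Thus \eqref{eq:final} is $O(L^{-16})(Y-Z)$. For each $\theta$ there are $O(L)$ values of $l_*$, and there are $O(\log m)$ values of $\theta$. Since $L\ge\log^2m$, the total is $o(Y-Z)$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Theorem~\ref{thm:hook} we may assume \eqref{eq:nothook}. By Propositions~\ref{prop:wide} and~\ref{prop:low} we may assume that $k<m^{2-\beta}$ and $|\mu|>m^{2-\gamma}$. By Corollary~\ref{cor:large} we may assume that $\lambda_2k<K_1m^3$. Choose $\eta$ as in Proposition~\ref{prop:cold}, and then $\delta$ as in Proposition~\ref{prop:hot}. If a relevant type is not cold, then $N_m(\ty)\le N(\ty)=\sum_{\tau\text{ hot}}N^\tau(\ty)$. So these two propositions show that the right-hand side of \eqref{eq:relevant} is at most $Y-Z$ when $m$ is large. Hence $X\le Y$, which is \eqref{eq:F}. \qed

\end{document}
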